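# The stable homology of mapping class groups and diffeomorphism groups of 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hatcher and Wahl proved homological stability for mapping class groups of 3-manifolds. We compute the stable homology. Let $M$ be any compact connected oriented 3-manifold with $g$ prime summands $S^1\times S^2$. In degrees at most $(g-2)/2$, the space $B\mathrm{Diff}(M)$ has the integral homology of the product of $Q_0(BSO(4)_+)$ with the moduli space of the irreducible summands of $M$. A similar formula holds for mapping class groups, with $K(\mathbb Z/2,2)$ in place of $BSO(4)$. It follows that the group completion of the moduli space of closed 3-manifolds under connected sum is the free infinite loop space on the irreducible ones. The same proof gives the stable homology of handlebody groups.

## 1. Introduction

Manifolds are smooth, compact and oriented, and diffeomorphisms preserve orientation. A 3-manifold $M$ comes with a compact subsurface $R\subset\partial M$, possibly empty. We write $\mathrm{Diff}(M)$ for the group of diffeomorphisms fixing $R$ pointwise, and $\Gamma(M)=\pi_0\mathrm{Diff}(M)$. Each prime summand inherits its part of $R$. Homology is integral, $Q=\Omega^\infty\Sigma^\infty$, and $Q_0$ denotes the base component.

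### Previous results

Hatcher and Wahl [HW] proved that $H_i(\Gamma(N\#P^{\#n}))$ is independent of $n$ for $n\ge 2i+2$, provided $R\subset\partial N$ contains a boundary component. The 2026 survey [B+, §12] records the calculation of this stable homology as open. The closest results are the following.

* Galatius [Ga] identified the stable homology of $\mathrm{Aut}(F_g)$ with that of $Q_0S^0$. Randal-Williams [RW] extended this to graphs with a map to a background space. Combined with the structure of the mapping class group [La, BBP], this leads to the answer for the single family $N=D^3$, $P=S^1\times S^2$.
* Hatcher announced that the stable homology is that of $Q_0(BSO(3)_+)$ for handlebody groups, and that of $Q_0(BSO(4)_+)$ for $B\mathrm{Diff}(\#_gS^1\times S^2)$. I know of no written proof of either statement. Botvinnik and Perlmutter [BP] proved a high-dimensional analogue of the first.
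* Lam [Lam] proved homological stability results for diffeomorphism groups of 3-manifolds. Ebert [Eb] showed that the direct analogue of the Madsen–Weiss theorem fails in dimension three.
* Boyd, Bregman and Steinebrunner [BBS1, BBS2] expressed $B\mathrm{Diff}(M)$ as a homotopy colimit over graphs and fibred it over the moduli space of the irreducible summands. They computed its rational cohomology for $\#_2S^1\times S^2$. They also mention forthcoming work of Barkan and Steinebrunner on modular $\infty$-operads, which I have not seen.

### Results

Let $\mathrm{Fr}(M)$ be the oriented frame bundle. A loop of diffeomorphisms drags each frame around a loop in $\mathrm{Fr}(M)$. Let $\Lambda(M)\subset\pi_1\mathrm{Diff}(M)$ be the subgroup for which all these loops are null-homotopic. Define $\widehat{B\Gamma}(M)$ by killing $\Lambda(M)\subset\pi_2B\mathrm{Diff}(M)$ and all higher homotopy groups of $B\mathrm{Diff}(M)$. For connected $M$, its only homotopy groups are
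$$\pi_1=\Gamma(M),\qquad \pi_2=\operatorname{im}\big(\pi_1\mathrm{Diff}(M)\to\pi_1\mathrm{Fr}(M)\big).$$
If each component of $M$ meets $R$ or contains a fixed ball, then $\widehat{B\Gamma}(M)=B\Gamma(M)$. This holds for all the Hatcher–Wahl families above.

**Theorem A.** *Let $M=P_1\#\cdots\#P_k\#(S^1\times S^2)^{\#g}$, with each $P_j\ne S^3$ irreducible. Put $M_{\rm irr}=P_1\sqcup\dots\sqcup P_k$. For $g\ge 2i+2$,*
$$H_i(B\mathrm{Diff}(M))\cong H_i\big(Q_0(BSO(4)_+)\times B\mathrm{Diff}(M_{\rm irr})\big),$$
$$H_i(\widehat{B\Gamma}(M))\cong H_i\big(Q_0(K(\mathbb Z/2,2)_+)\times \widehat{B\Gamma}(M_{\rm irr})\big).$$

Diffeomorphisms of $M_{\rm irr}$ may permute its components. The isomorphisms come from zigzags of maps of spaces, so they also identify the cohomology rings in this range.

The Barratt–Priddy–Quillen–Segal theorem, with stability for extended symmetric powers, gives the following consequence.

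**Corollary B.** *Let $\emptyset\neq R\subset\partial N$, and suppose $P$ has a summand $S^1\times S^2$. Let $P_1,\dots,P_r$ be the distinct nontrivial irreducible summands of $P$. Obtain $N'$ from $N_{\rm irr}$ by deleting the copies of the $P_j$ that miss $R$. For $n\ge2i+2$,*
$$H_i(\Gamma(N\#P^{\#n}))\cong H_i\Big(Q_0(K(\mathbb Z/2,2)_+)\times\prod_{j=1}^rQ_0(\widehat{B\Gamma}(P_j)_+)\times\widehat{B\Gamma}(N')\Big).$$

The next result is a space-level form of the prime decomposition theorem.

**Theorem C.** *Let $M$ range over closed connected 3-manifolds, and let $N$ range over the irreducible ones, including $S^3$. Under connected sum,*
$$\Omega B\Big(\coprod_M B\mathrm{Diff}(M\ \mathrm{rel}\ D^3)\Big)\simeq Q\Big(\big(\coprod_NB\mathrm{Diff}(N)\big)_+\Big).$$
*The same holds with $B\Gamma(M\ \mathrm{rel}\ D^3)$ on the left and $\widehat{B\Gamma}(N)$ on the right.*

**Theorem D.** *Let $\mathcal H_g$ be the mapping class group of a genus $g$ handlebody. Then $H_i(\mathcal H_g)\cong H_i(Q_0(BSO(3)_+))$ for $g\ge2i+2$.*

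The main new results are A, B and C in the presence of irreducible summands. Theorem D and the case $k=0$ of Theorem A prove Hatcher's two announced statements. We do not treat stabilization by a manifold $P$ with no $S^1\times S^2$ summand. That case behaves differently [HW, Example 6.6].

### Method

We build a space $W$ whose points are 3-manifolds and whose paths are surgeries on 2-spheres. Attaching handles shows that it suffices to use connected manifolds, which relates $W$ to the stable homology. Cutting along spheres shows that it also suffices to use unions of irreducible manifolds. What remains is a complex of trees, and we contract it explicitly.

The bookkeeping of surgeries is modelled on Madsen and Weiss [MW]. Decomposing these moduli spaces along graphs is an idea from [Gi, BBS2]. The proof uses neither scanning nor Galatius's theorem.

## 2. Marked manifolds

From now on manifolds may be disconnected or empty. A *mark* is an orientation-preserving embedding $D^3\to\operatorname{int}M$. Marks are disjoint and are fixed by diffeomorphisms. Let $M^\circ$ be the complement of their interiors. The words *prime* and *irreducible* always refer to $M$. A sphere in $M^\circ$ is *essential* if it bounds no ball in $M$.

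We treat three settings at once.

* **(D)** $\mathcal M(M)=B\mathrm{Diff}(M)$.
* **(Γ)** $\mathcal M(M)=\widehat{B\Gamma}(M)$.
* **(H)** $\mathcal M(M)=B\mathrm{Diff}(M)$, where all components are handlebodies, $R=\emptyset$, and marks are half-balls at the boundary. In this setting replace spheres by properly embedded discs, $\#$ by boundary connected sum, $S^3$ by $D^3$, and $S^1\times S^2$ by $S^1\times D^2$. "Irreducible" means "a ball", and a disc is essential if it cuts off no ball.

By the Smale conjecture [Ha1], the space $\mathcal M(S^3)$ is respectively $BSO(4)$, $K(\mathbb Z/2,2)$ and $BSO(3)$.

For a finite set $S$, let $\mathcal M[S]$ be the disjoint union of the $\mathcal M(M)$ over all manifolds with marks indexed by $S$. In (D) and (H) it is the classifying space of a topological groupoid. In (Γ) it is the classifying space of the 2-groupoid of marked manifolds, diffeomorphisms, and homotopy classes of isotopies modulo $\Lambda$.

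There are two basic operations. We can *forget* a mark. We can also *join* an ordered pair of marks by connected sum, which creates a parametrised neck $S^2\times[-1,1]$. Conversely, given a system $\Sigma$ of parametrised spheres, let $M|\Sigma$ be obtained by cutting along $\Sigma$ and capping with marked balls.

These operations commute with each other and with disjoint union, up to canonical diffeomorphism. They are defined in (Γ) because they preserve $\Lambda$. For joining, this holds because a new component contains a fixed neck.

Joining a mark to a twice-marked $S^3$ amounts to shrinking that mark, and is an equivalence. Joining it to a thrice-marked $S^3$ gives a map $\mu$, which is a homotopy section of forgetting. Joining it to a twice-marked $S^1\times S^2$ gives the stabilization map $t$.

### Systems

Let $M$ have marks $S$. For a finite set $F$, put $F^\pm=F\times\{+,-\}$.

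* The space of $F$-indexed *sphere systems* is the homotopy fibre over $M$ of the joining map $\mathcal M[S\sqcup F^\pm]\to\mathcal M[S]$.
* The space of $F$-indexed *systems of $r$-tuples of marks* is the homotopy fibre over $M$ of the forgetful map $\mathcal M[S\sqcup (F\times\{1,\dots,r\})]\to\mathcal M[S]$.

In (D), isotopy extension identifies these with $\mathrm{Emb}(F\times S^2,\operatorname{int}M^\circ)$ and with a framed configuration space. Setting (H) is analogous.

Each of these spaces is a contravariant functor of $F$ under injections. Its Grothendieck construction is an $\infty$-category of systems, whose morphisms are inclusions of subsystems. The empty system is an initial object. A category is called contractible if its classifying space is.

We verify the following four properties in §§6–7.

**(P1)** The moduli space of the once-marked $S^3$ is contractible.

**(P2)** Let $r\in\{1,2\}$ and $\emptyset\ne\Pi\subset(\pi_0M)^r$. The category of nonempty systems of $r$-tuples of marks, each tuple lying in components specified by an element of $\Pi$, is contractible.

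**(P3)** If $M$ is connected and not irreducible, the category of nonempty systems of essential spheres is contractible.

**(P4)** Let $M$ be connected, with at least one mark and with $g\ge2i+2$ summands $S^1\times S^2$. Then $t$ is an isomorphism on $H_i(\mathcal M(M))$. So is forgetting a mark, provided another mark remains.

**Lemma 2.1.** *For $M$ as in (P4), joining a pair is an isomorphism on $H_i$ if another mark remains. Forgetting the last mark is also an isomorphism on $H_i$.*

*Proof.* The first claim holds because $t$ is homotopic to $\mu^2$ followed by joining.

For the second, (P2) expresses the unmarked moduli space as the homotopy colimit of the marked ones. The indexing category is that of nonempty finite sets and injections, which is contractible. By (P4), all maps in this diagram are isomorphisms on $H_q$ for $q\le i$. The homotopy colimit spectral sequence gives the claim. ∎

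**Lemma 2.2.** *The following categories are contractible.*

1. *The category of complete sphere systems in $M$, meaning those $\Sigma$ for which every component of $M|\Sigma$ is irreducible.*
2. *For $M\neq\emptyset$ with $\pi_0M$ partitioned into blocks, the category of systems of pairs of marks that connect all the blocks.*

*Proof.* (1) The category is a product over the components of $M$, so assume $M$ is connected. We induct on the number of prime summands. If $M$ is irreducible, the empty system is initial.

Otherwise the category $\mathcal K^c$ of complete systems lies in the category $\mathcal K^e$ of systems containing an essential sphere. Discarding inessential spheres deformation retracts $\mathcal K^e$ onto the category in (P3). So $\mathcal K^e$ is contractible.

For $\Sigma\in\mathcal K^e$, the comma category $\Sigma/\mathcal K^c$ is the category of complete systems in $M|\Sigma$. Each component of $M|\Sigma$ has fewer prime summands than $M$, so this category is contractible. Quillen's Theorem A gives $|\mathcal K^c|\simeq|\mathcal K^e|$.

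(2) Induct on the number of blocks. With one block the empty system is initial. Otherwise, call a pair essential if its marks lie in different blocks, and repeat the argument with (P2) in place of (P3). The comma category under a system with an essential pair is an instance of (2) with fewer blocks. ∎

## 3. The surgery space

Fix a disjoint union $Z$ of irreducible manifolds other than $S^3$. In setting (H), $Z=\emptyset$. A manifold has *type $Z$* if the nontrivial irreducible summands of all its components together form $Z$. Joining and forgetting preserve the type, by uniqueness of prime decomposition.

Let $W_p$ be the moduli space of triples $(E,\ell,M)$, where

* $E$ is a finite set,
* $\ell:E\to\{1,\dots,p\}$ is a *level* function, and
* $M\in\mathcal M[E^\pm]$ has type $Z$.

Isomorphisms of triples include level-preserving bijections of $E$.

A monotone map $\theta:[q]\to[p]$ acts as follows. It joins the pairs of level at most $\theta(0)$ and forgets those of level greater than $\theta(q)$. It gives level $j$ to the pairs with $\theta(j-1)<\ell\le\theta(j)$. This defines a simplicial space $W_\bullet$. The $j$th vertex of a simplex is obtained by joining the pairs of level at most $j$ and forgetting the others.

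We need four related simplicial spaces.

* $U_\bullet\subset W_\bullet$ consists of the simplices whose vertices are all unions of irreducible manifolds. It suffices to check the last vertex.
* $W^*_\bullet$ is defined like $W_\bullet$, with one extra *base mark*.
* $C_\bullet\subset W^*_\bullet$ consists of the simplices whose vertices are all connected. Equivalently, $M$ is connected.
* $J_\bullet$ records only $(E,\ell)$.

We drop the bullet to denote realisations. Since $J_\bullet$ is the bar construction on the groupoid of finite sets, $J\simeq QS^1$ [Se]. All our spaces map to $J$.

We will use the following homotopies. Suppose a natural construction adds one pair $e$ to every simplex. The $p$-simplices of $\Delta^1$ correspond to $\{0,\dots,p+1\}$. Give $e$ the corresponding level, where $0$ means joined and $p+1$ means forgotten. This is a simplicial homotopy between joining $e$ and forgetting $e$. We call it *varying the level* of $e$.

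Let $b$ denote disjoint union with an unmarked $S^3$, and let $W[b^{-1}]$ be its mapping telescope.

**Proposition 3.1.** *The maps*
$$C\longrightarrow W^*\longrightarrow W[b^{-1}]\longleftarrow U[b^{-1}]$$
*are equivalences over $J$. The middle map forgets the base mark.*

*Proof.* We first show that $U\simeq W$, following the proof of Quillen's Theorem A. Let $D_{q,p}\subset W_{q+1+p}$ consist of the simplices whose front $q$-face lies in $U_q$. Front and back faces give maps $U\leftarrow|D|\to W$.

The left map is an equivalence, because $D_{q,\bullet}\to U_q$ has an extra degeneracy. For the same reason, both maps $W\leftarrow|W_{\bullet+1+\bullet}|\to W$ are equivalences. Comparing these two diagrams, it suffices to show that $|D_{\bullet,p}|\to W_p$ is an equivalence for each $p$.

A $q$-simplex of the homotopy fibre over $(E,\ell,M)$ is a chain $F_0\supset\dots\supset F_q$ of complete sphere systems in $M$. Here $F_j$ consists of the pairs with levels $j+1,\dots,q+1$. So this fibre is contractible by Lemma 2.2(1).

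For $C\to W^*$, exchange front and back. The fibre over $(E,\ell,M)$ is now the nerve of the category of systems of new pairs that, together with $E$, connect $M$. It is contractible by Lemma 2.2(2).

Finally, let $\phi:W^*\to W$ forget the base mark. Let $\iota:W\to W^*$ add a component $S^3$ carrying the base mark. Then $\phi\iota=b$.

Given a simplex of $W^*$, add a twice-marked $S^3$. Pair one of its marks with the old base mark, and make the other the new base mark. Varying the level of this pair is a homotopy from $\iota\phi$ to shrinking the base mark. So $\iota\phi$ is an equivalence. The telescope of $W^*\to W\to W^*\to\cdots$ is therefore equivalent to both $W^*$ and $W[b^{-1}]$. ∎

Let $M_g$ be the connected once-marked manifold of type $Z$ with $g$ summands $S^1\times S^2$. Put $\mathcal M_\infty=\operatorname{hocolim}_g\mathcal M(M_g)$.

**Proposition 3.2.** *There is a homology equivalence $\mathbb Z\times\mathcal M_\infty\to\operatorname{hofib}(C\to J)$.*

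*Proof.* Applying $t$ at the base mark gives a self-map of $C_\bullet$ over $J_\bullet$. It can be performed by joining the base mark to a four-times-marked $S^3$ and then joining two of the new marks. Varying the level of that last pair stays inside $C_\bullet$. This shows that $t:C\to C$ is homotopic to shrinking the base mark. Hence $C\simeq C[t^{-1}]$ over $J$.

The homotopy fibre of $C_p[t^{-1}]\to J_p$ over $(E,\ell)$ is the analogue of $\mathbb Z\times\mathcal M_\infty$ with $1+2|E|$ marks. Simplicial operators act on these fibres by joining and forgetting. They are homology equivalences by (P4) and Lemma 2.1. The homology fibration theorem of McDuff and Segal [MS] says that, under this condition, the fibre over a vertex maps by a homology equivalence to the homotopy fibre of the realisation. ∎

## 4. Contracting the trees

Write $\mathrm{Sym}(X)=\coprod_n(X^n)_{h\Sigma_n}$ for the free $E_\infty$-space on $X$.

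For a connected irreducible $N$, let $Y(N)_p$ be the space of triples $(E,\ell,M)$ for which joining all pairs gives $N$. Every sphere in $N$ bounds a ball. So the graph with vertices $\pi_0M$ and edges $E$ is a tree. If $N=S^3$, all its vertices are copies of $S^3$. Otherwise one vertex, the *root*, is a copy of $N$, and the rest are copies of $S^3$.

Joining contracts an edge and forgetting deletes it. For $N\ne S^3$, we make $Y(N)_\bullet$ a simplicial space by keeping only the tree that contains the root.

Let $A_\bullet$ denote $U_\bullet$ for $Z=\emptyset$. It is a simplicial $E_\infty$-space under disjoint union, and $A_p=\mathrm{Sym}(Y(S^3)_p)$. The functor from $E_\infty$-spaces to spectra commutes with realisation and sends $\mathrm{Sym}(X)$ to $\Sigma^\infty_+X$. The spectrum of $A$ is therefore
$$\mathbf A=|\Sigma^\infty_+Y(S^3)_\bullet|,$$
where a face map sends a tree to the sum of the resulting trees. Let $\mathbf A_k$ be the part built from trees with at most $k$ edges.

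**Proposition 4.1.**

1. *The map $\mathbf A_1\to\mathbf A$ is an equivalence.*
2. *For $N\ne S^3$, the map $\mathcal M(N)=Y(N)_0\to |Y(N)_\bullet|$ is a homology equivalence.*

*Proof.* Call a tree *large* if it has at least two edges in case (1), or at least one edge in case (2). In both cases, the stable cofibre $\mathbf T$ of the map is built from large trees, with face maps discarding all other trees. It is connective, so it suffices to show that it is acyclic.

**Step 1: numbering the leaves.** A *leaf* is a univalent vertex other than the root. Its edge is a *leaf edge*.

Suppose a large tree $T'$ arises from $T$ by face maps. Each leaf of $T'$ is cut off by an edge, and the corresponding side of that edge in $T$ contains a leaf of $T$. Different leaves of $T'$ give disjoint sides. So the number of leaves cannot increase. If it stays the same, we get a canonical bijection of leaves, compatible with composition.

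We can therefore filter $\mathbf T$ by the number of leaves. The $n$th quotient, for $n\ge1$, is $\mathbf T(n)_{h\Sigma_n}$. Here $\mathbf T(n)$ is built from large trees with leaves numbered $1,\dots,n$, and its face maps also discard trees with fewer leaves. It suffices to show that $\mathbf T(n)$ is acyclic.

**Step 2: the differential.** Filter $\mathbf T(n)$ by the number of edges. A tree $T$ with numbered leaves has no automorphisms. Let $\mathcal M(T)\subset\mathcal M[E(T)^\pm]$ be the union of the components with underlying tree $T$, allowing both directions of each edge. The filtration quotients are wedges of the spectra
$$\Sigma^\infty_+\mathcal M(T)\wedge(S^1)^{\wedge E(T)}.$$
The characteristic map of such a piece is defined on $\mathcal M(T)\times(\Delta^1)^{E(T)}$ by varying all the levels.

The spectral sequence of this filtration thus has
$$E^1=\bigoplus_TH_*(\mathcal M(T))\otimes\det\mathbb Z^{E(T)},\qquad d^1(x\otimes\omega)=\sum_e(j_e-f_e)x\otimes\iota_e\omega .$$
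Here $j_e$ joins $e$, the map $f_e$ forgets $e$, and $\iota_e$ is contraction in the exterior algebra. Only large trees with $n$ leaves and exactly one edge fewer are retained.

If $e$ is not a leaf edge, deleting it leaves retained trees with at most $|E(T)|-2$ edges. So $f_e=0$.

If $e$ is a leaf edge, its leaf is a once-marked $S^3$, which by (P1) we may take to be a fixed standard one. Joining a mark to this manifold is naturally diffeomorphic to forgetting the mark. The isolated $S^3$ created by $f_e$ is discarded. So $j_e=f_e$.

We conclude that
$$d^1(x\otimes\omega)=\sum_{e\ \text{not a leaf edge}}j_ex\otimes\iota_e\omega .$$

**Step 3: a contraction.** Consider the neck belonging to the edge at leaf $1$. Split it into two shorter necks with the same parametrisation. This subdivides the edge and creates one new non-leaf edge $e'$. Let $\delta$ be the resulting map of moduli spaces.

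Then $j_{e'}\delta\simeq\mathrm{id}$. Also $j_e\delta\simeq\delta j_e$ for every non-leaf edge $e$ of $T$, since these operations take place at different necks. Define
$$h(x\otimes\omega)=\delta_*x\otimes(e'\wedge\omega).$$
Summing over the non-leaf edges $e$ of $T$, we obtain
$$d^1h(x\otimes\omega)=x\otimes\omega-\sum_e\delta_*j_ex\otimes(e'\wedge\iota_e\omega)=x\otimes\omega-hd^1(x\otimes\omega).$$
Hence $E^2=0$. The filtration is exhaustive and bounded below, so $\mathbf T(n)$ is acyclic. ∎

**Corollary 4.2.** *There is a fibre sequence*
$$Q(\mathcal M(S^3)_+)\longrightarrow\Omega^\infty\mathbf A\longrightarrow J,$$
*and the second map is zero on $\pi_1$. The map $A[b^{-1}]\to\Omega^\infty\mathbf A$ is a homology equivalence over $J$.*

*Proof.* We have $\mathbf A_0=\Sigma^\infty_+\mathcal M(S^3)$. A one-edge tree consists of two once-marked copies of $S^3$, so its moduli space is contractible by (P1). Thus $\mathbf A_1/\mathbf A_0$ is the realisation of $[p]\mapsto\Sigma^\infty_+\{1,\dots,p\}$. It maps by a levelwise equivalence to the spectrum of $J$, since $J_p=\mathrm{Sym}\{1,\dots,p\}$. Proposition 4.1(1) now gives the fibre sequence.

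We have $\pi_0A=\{1,b\}$ with $b^2=b$, so $\pi_0\mathbf A=0$. The boundary map $\pi_1J=\mathbb Z\to\pi_0\mathbf A_0=\mathbb Z$ is therefore onto, hence injective. This proves the claim about $\pi_1$. The last claim is the group completion theorem [MS]. ∎

**Corollary 4.3.** *For every $Z$, disjoint union gives a homology equivalence $A[b^{-1}]\times\mathcal M(Z)\to U[b^{-1}]$ over $J$.*

*Proof.* Let $Z$ consist of $n_j$ copies of $N_j$, with the $N_j$ distinct. A component meeting $R$ counts as distinct from all others. Then
$$U_p\simeq A_p\times\prod_j(Y(N_j)_p^{n_j})_{h\Sigma_{n_j}}.$$
Projection to the second factor is simplicial and $A_\bullet$-invariant. So the homotopy orbit space of $U$ under $A$ is $\prod_j(|Y(N_j)_\bullet|^{n_j})_{h\Sigma_{n_j}}$.

By Proposition 4.1(2), the $A$-equivariant map $A\times\mathcal M(Z)\to U$ is a homology equivalence on homotopy orbits. Let $V$ be the relative homology of this map over a field $\mathbb F$. The bar spectral sequence starts from $\operatorname{Tor}^{H_*(A)}(\mathbb F,V)$ and converges to zero.

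The class $b$ is a central idempotent acting as $1$ on $\mathbb F$. So this Tor equals $\operatorname{Tor}^{bH_*(A)}(\mathbb F,bV)$. The graded algebra $bH_*(A)$ is connected. If $bV$ were nonzero, its lowest nonzero group would survive in the spectral sequence. Hence $V[b^{-1}]=bV=0$. This holds for every field, which proves the claim. ∎

## 5. Proofs of the theorems, assuming (P1)–(P4)

We have constructed homology equivalences over $J$:
$$C\longrightarrow W[b^{-1}]\longleftarrow A[b^{-1}]\times\mathcal M(Z)\longrightarrow\Omega^\infty\mathbf A\times\mathcal M(Z).\tag{5.1}$$
The last space maps trivially on $H_1$ to $H_1(J)=\pi_1J$, so all of them do.

A homology equivalence between connected spaces with this property induces a homology equivalence on homotopy fibres. To see this, lift it to the universal cover of $J$. In the relative Serre spectral sequence over that cover, the lowest nonzero relative homology group of the fibres would survive.

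By Proposition 3.2 and Corollary 4.2, there is therefore a zigzag of homology equivalences between
$$\mathbb Z\times\mathcal M_\infty\qquad\text{and}\qquad Q(\mathcal M(S^3)_+)\times\mathcal M(Z).$$

**Theorems A and D.** Restrict to one component. By (P4) and Lemma 2.1, we may replace $\mathcal M_\infty$ by the unmarked moduli space on $H_i$ whenever $g\ge2i+2$. Settings (D) and (Γ) give Theorem A. Setting (H) gives Theorem D, since the diffeomorphism group of a handlebody of genus $g\ge2$ has contractible components [Ha2]. ∎

**Theorem C.** Take the disjoint union of (5.1) over all closed $Z$. Then $\coprod_Z\mathcal M(Z)=\mathrm{Sym}(X)$, where $X=\coprod_{N\ne S^3}\mathcal M(N)$. The space $C_0$ is now the homotopy commutative monoid in the theorem. By the group completion theorem, $\Omega BC_0$ is homology equivalent to the telescope of $C_0$ under a sequence of connected sums in which every prime occurs infinitely often.

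Connected sum with a prime $N$ at the base mark acts on $C_\bullet$ over $J_\bullet$. It amounts to adding marks near the base mark, adding a disjoint marked copy of $N$ if $N$ is irreducible, and joining one pair.

Vary the level of this pair. In $W[b^{-1}]$, this gives a homotopy to disjoint union with $N$, or to the identity if $N=S^1\times S^2$. The homotopy covers translation in $J$ along the generating loop. So on homotopy fibres the two operations differ by the monodromy of that loop.

Monodromy and disjoint union commute with the last two maps of (5.1). On $Q(\mathcal M(S^3)_+)\times\mathrm{Sym}(X)$, the monodromy is a self-equivalence of the first factor. Passing to telescopes gives a zigzag of homology equivalences from $\Omega BC_0$ to
$$Q(\mathcal M(S^3)_+)\times Q(X_+)\simeq Q\big((\mathcal M(S^3)\sqcup X)_+\big).$$
Both ends are simple spaces, so they are local for integral homology [Bo]. Hence they are equivalent. ∎

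## 6. The four properties for diffeomorphism groups

In settings (D) and (H), property (P1) is the Smale conjecture [Ha1]. For the others we pass from discrete complexes to topological ones, by an argument of Galatius and Randal-Williams [GRW, §2 and §5].

**Lemma 6.1.** *Let $K$ be a simplicial complex whose vertex set $V$ is a metrisable space. Suppose the set $K(F)\subset V^F$ of injections onto a simplex is open for every finite $F$. Let $L\subset K$ be a subcomplex, regarded as discrete. Suppose $L\cap\operatorname{lk}\sigma$ is $(n-m)$-connected for every simplex $\sigma$ of $K$ with $m\ge0$ vertices. Then $\operatorname{hocolim}_{F\ne\emptyset}K(F)$ is $n$-connected.*

*Proof.* Let $D(F)$ be the space of pairs $(\sigma,y)$ with $\sigma\in K(F)$ and $y\in|L\cap\operatorname{lk}\sigma|$. By openness, $D(F)\to K(F)$ is a Serre microfibration. Its fibres are $(n-|F|)$-connected, so it is an $(n-|F|+1)$-connected map [GRW, §2].

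The homotopy colimit is built from the homotopy $\Sigma_F$-orbits of $K(F)\times\Delta^{|F|-1}$. Hence $\operatorname{hocolim}D\to\operatorname{hocolim}K$ is $n$-connected. The straight-line homotopy from $\sigma$ to $y$ factors this map through $|L|$. That space is $n$-connected by the case $m=0$. ∎

### Property (P2)

Take as vertices the $r$-tuples of frames, at distinct points, of the allowed types. In (H) these are frames of the boundary. Vertices span a simplex when all their points are distinct. Every finite subcomplex of a link can be coned off within that link by a vertex using new points. Apply Lemma 6.1 with $L=K$.

### Property (P3)

Let $K$ be the complex of disjoint essential parametrised spheres in $M^\circ$. A finite subcomplex of the link of a nonempty simplex $\sigma$ is coned off by a close parallel copy of a sphere of $\sigma$. By Lemma 6.1, it remains to show that the discrete complex $K$ is contractible. This is a standard surgery argument; compare [BBS1].

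Given a finite subcomplex $K_0$, choose an essential sphere $s_0$ transverse to all its vertices. If $s_0$ misses them all, it cones off $K_0$.

Otherwise consider all discs in $s_0$ bounded by a circle of $s_0\cap s$, for $s\in K_0$. Choose an inclusion-minimal one $\Delta$, with $\partial\Delta\subset s$. Its interior misses $s$. It also misses every vertex of $K_0$ that is disjoint from $s$.

Surger $s$ along $\Delta$ and push the two resulting spheres off $s$. At least one of them, $s'$, is essential, since otherwise $s$ would bound a ball. The sphere $s'$ misses $s$ and all neighbours of $s$ in $K_0$, and it meets $s_0$ in fewer circles than $s$ does. Replacing $s$ by $s'$ is therefore a homotopy of $K_0$ that lowers the total number of circles. Induction finishes the proof.

In (H), also allow subdiscs of $s_0$ cut off by arcs. Surgery along such a subdisc gives two discs, at least one of them essential. Surgery along a circle gives a disc with parallel boundary, which is again essential. The rest of the argument is unchanged.

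### Property (P4)

In (H), the diffeomorphism group of a marked handlebody has contractible components [Ha2]. So (P4) is [HW, Theorem 1.8].

For (D) we adapt the argument of [HW]; see also [Lam]. A complex is *weakly Cohen–Macaulay (wCM) of dimension $n$* if it is $(n-1)$-connected and the link of each $p$-simplex is $(n-p-2)$-connected.

**Step 1: nonseparating spheres.** Let $M$ be connected with $g$ summands $S^1\times S^2$. Let $\mathcal N(M)$ be the discrete complex of systems of unparametrised spheres in $M^\circ$ with connected complement. We claim it is wCM of dimension $g-1$.

The link of $\sigma$ is $\mathcal N(M|\sigma)$, so it suffices to prove $(g-2)$-connectivity. We may assume $g\ge1$. Then $\mathcal N(M)$ lies in the complex of essential spheres, which is contractible by the surgery argument above.

Call a simplex of that complex *bad* if its dual graph has no loop edges. Every simplex outside $\mathcal N(M)$ has a bad face. If two faces of a simplex are bad, so is their union.

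For a bad $p$-simplex $\sigma$, the simplices of its link that create no further bad faces form the join of the $\mathcal N(M_j)$, over the components $M_j$ of $M|\sigma$. Each $M_j$ has fewer prime summands than $M$. The dual graph has $p+1$ edges and at least two vertices, so the $M_j$ have at least $g-p$ summands $S^1\times S^2$ in total. By induction on the number of prime summands, the join is $(g-p-2)$-connected. The link argument [HV, §2.1] now shows that $\mathcal N(M)$ is $(g-2)$-connected.

**Step 2: tethered spheres.** Fix marks $x_0,x_1$ of $M$, possibly equal. Fix disjoint embeddings $I_\epsilon:\mathbb R\to\partial x_\epsilon$ for $\epsilon=0,1$.

A *tether* is a normally framed embedded arc in $M^\circ$ from $I_0(r)$ to $I_1(r)$, for some $r$, with standard framing at its ends. A *tethered sphere* is a tether together with a nonseparating sphere that meets it transversely in one point. Let $K$ be the complex of disjoint tethered spheres whose spheres span a simplex of $\mathcal N(M)$.

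By general position, we can choose inductively a countable dense set of pairwise disjoint tethers. Let $L\subset K$ be the full subcomplex using only these tethers.

The projection $L\to\mathcal N(M)$ is a *join complex* in the sense of [HW, Definition 3.2]: every simplex lifts, and the lifts of its vertices can be chosen independently. Indeed, each sphere needs a tether that crosses it once and misses the other spheres. Such tethers exist by nonseparation and density.

Removing a neighbourhood of a $p$-simplex from $M^\circ$ leaves the same marked manifold with $p+1$ fewer summands $S^1\times S^2$. The projection of the link of the simplex is the complex $\mathcal N$ of this smaller manifold. It is wCM of dimension $g-p-2$.

By [HW, Theorem 3.6], a join complex over a wCM complex of dimension $n$ is $(n/2-1)$-connected if the projected link of each $p$-simplex is wCM of dimension $n-p-2$. So $L$ is $(g-3)/2$-connected.

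The same argument applies in the complement of any simplex $\sigma$ of $K$ with $m$ vertices. It shows that $L\cap\operatorname{lk}\sigma$ is $(g-m-3)/2$-connected.

Order the vertices of each simplex of $K$ by $r$, and call the resulting semi-simplicial space $K_\bullet$. By Lemma 6.1, its realisation is $\lfloor(g-3)/2\rfloor$-connected.

**Step 3: the spectral sequence.** Write $\mathcal M_g$ for the moduli space with $g$ summands $S^1\times S^2$, keeping the marks and other summands fixed. Let $\beta:\mathcal M_g\to\mathcal M_{g+1}$ attach $S^2\times I$ to $M^\circ$, with one end glued along a disc in $\partial x_0$ and the other along a disc in $\partial x_1$.

Take $M$ with $g+1$ such summands. By prime decomposition, isotopy extension and $\mathrm{Diff}(S^2)\simeq SO(3)$, the homotopy orbit space of $K_p$ under $\mathrm{Diff}(M)$ is $\mathcal M_{g-p}$. Each face map glues back one tethered sphere, so it is homotopic to $\beta$.

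The augmented spectral sequence has $E^1_{p,q}=H_q(\mathcal M_{g-p})$ for $-1\le p\le g$. It converges to zero for $p+q\le(g-2)/2$. The differential $d^1$ is $\beta_*$ for even $p$ and zero for odd $p$.

We show by induction on $i$ that $\beta_*$ is onto $H_i(\mathcal M_{g+1})$ for $g\ge2i+1$, and injective on $H_i(\mathcal M_g)$ for $g\ge2i+2$. The inductive hypothesis gives $E^2_{p,q}=0$ when $q<i$ and $g\ge2q+p+2$. So no higher differential hits $E^2_{-1,i}=\operatorname{coker}\beta_*$ when $g\ge2i+1$. Likewise none hits $E^2_{0,i}=\ker\beta_*$ when $g\ge2i+2$. In these ranges both groups lie where the abutment vanishes, so they are zero.

If $x_0=x_1$, then $\beta\simeq t$. If $x_0\ne x_1$, then $\beta$ glues a four-holed 3-sphere along two of its boundary spheres. Splitting it into two three-holed spheres shows that $\beta$ factors through $\mu$. So $\mu$ is onto $H_i(\mathcal M_g)$ for $g\ge2i+2$. Since $\mu$ is a section of forgetting, (P4) follows. ∎

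## 7. The four properties for mapping class groups

In setting (Γ), property (P1) follows from the case (D). Property (P4) is [HW, Theorem 6.1 and Corollary 6.2].

### Property (P2)

In dimension three, the framed configuration space of a set $F$ has the same fundamental groupoid as $\mathrm{Fr}(M)^F$. For connected $M$ and $F\neq\emptyset$, the kernel of $\pi_1\mathrm{Diff}(M)\to\pi_1\mathrm{Fr}(M)^F$ is exactly $\Lambda(M)$.

Now compare the long exact sequences for forgetting $F$ in settings (D) and (Γ), one component at a time. The homotopy fibre in (Γ) is the 1-truncation of the fibre in (D). It is therefore $(\tau_{\le1}\mathrm{Fr}(M))^F$, naturally in $F$.

So the category in (P2) is that of nonempty finite sets equipped with a map to a fixed nonempty space. Adjoining one fixed element is an endofunctor. It receives natural transformations from the identity and from a constant functor. This proves (P2).

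The same computation gives an exact sequence that we need below. If $M$ is connected and already has a mark, then adding marks $F$ gives
$$1\to\pi_1\mathrm{Fr}(M)^F\xrightarrow{\ \mathrm{push}\ }\Gamma(M,F)\to\Gamma(M)\to1,\tag{7.1}$$
which is split by $\mu$.

Since $M$ is parallelisable, the map $w\mapsto\bar w$ from $\pi_1\mathrm{Fr}(M)$ to $\pi_1M$ has kernel $\mathbb Z/2$. Pushing a mark along the generator of this kernel gives the twist about the boundary sphere of that mark.

### Cutting along spheres

**Lemma 7.1.** *Let $M_1,M_2$ be connected, each with a chosen mark. Joining both marks to a thrice-marked $S^3$ gives an injection $\Gamma(M_1)\times\Gamma(M_2)\to\Gamma(M_1\#M_2)$.*

*Proof.* We follow the proof of [HW, Proposition 2.3]. That proof shows, using [HL], that for a manifold with a fixed boundary sphere, the product of the mapping class groups of its punctured prime summands injects into its mapping class group. Call this injection $\Psi$. Other marks count as summands $D^3$ with fixed boundary.

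Suppose $f_1\#f_2$ is trivial. Since $M_j^\circ$ is a retract of $(M_1\#M_2)^\circ$, the map $f_j$ preserves the homotopy classes of the spheres splitting off the prime summands of $M_j^\circ$. By Laudenbach's theorem [La], we can isotope $f_j$ to preserve these spheres. A further isotopy makes it the identity on the central punctured ball. Thus $f_j$ lies in the image of $\Psi$ for $M_j$. Injectivity of $\Psi$ for $M_1\#M_2$ gives $f_1=f_2=1$. ∎

**Lemma 7.2.** *Let $M$ be connected with a mark $*$. Let $\Sigma$ be a system of spheres, none of which bounds a ball in $M^\circ$. The kernel of $\Gamma(M|\Sigma)\to\Gamma(M)$ is $(\mathbb Z/2)^\Sigma$. A basis consists of the products $\tau_s^+\tau_s^-$ of the twists on the two sides of each $s\in\Sigma$.*

*Proof.* These elements commute, square to one, and lie in the kernel. By cutting one sphere at a time, it suffices to treat a single sphere $s$. Then $\tau^+\tau^-\ne1$ by (7.1). Let $f$ lie in the kernel.

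*Suppose $s$ separates.* Write $M|s=M_1\sqcup M_2$, with $*$ and $s^+$ in $M_1$. By (7.1), $f=(\mathrm{push}(w)\mu(f_1),f_2)$. We claim that $\bar w=1$.

The image of $f$ acts trivially on $\pi_1M=\pi_1M_1*\pi_1M_2$, and it carries the second factor to its conjugate by $\bar w$. If $\pi_1M_2\ne1$, this forces $\bar w=1$.

If $\pi_1M_2=1$, then $M_2^\circ$ is a punctured 3-sphere by the Poincaré conjecture. By hypothesis it has a boundary sphere other than $s$. The homotopy classes of paths from $*$ to that sphere form a free $\pi_1M$-set, and $f$ multiplies the standard path by $\bar w$. So again $\bar w=1$.

Thus $\mathrm{push}(w)$ is a power of $\tau^+$. After multiplying $f$ by $\tau^+\tau^-$ if necessary, we may assume $w=1$. The image of $f$ is then $f_1\#f_2$, so $f=1$ by Lemma 7.1.

*Suppose $s$ does not separate.* Write $f=\mathrm{push}(w_+,w_-)\mu^2(f_1)$. On $\pi_1M=\pi_1(M|s)*\langle x\rangle$, it sends $x$ to $\bar w_+x\bar w_-^{-1}$. Hence $\bar w_\pm=1$.

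Modulo $\tau^+\tau^-$, we therefore have $f=(\tau^+)^a\mu^2(f_1)$. Its image is $f_1\#\tau^a$, where $\tau$ is the twist about the nonseparating sphere of $S^1\times S^2$. That twist is nontrivial [HW, Remark 2.4]. By Lemma 7.1, $f_1=1$ and $a$ is even. ∎

### Property (P3)

Let $M$ be connected and not irreducible. Assume first that it has at least one mark.

**Step 1: the complex of isotopy classes.** Let $L$ be the complex of isotopy classes in $M^\circ$ of essential spheres, with simplices given by disjoint representatives. We show that $L$ is contractible.

If $M$ has a boundary sphere, a parallel sphere is a cone point. Otherwise $L$ is a full subcomplex of the complex $\mathcal S$ of spheres in $M^\circ$ that neither bound a ball nor are boundary-parallel. The complex $\mathcal S$ is contractible [HW0, Theorem 3.1].

With one mark, $L=\mathcal S$. In general, a simplex $\sigma$ of $\mathcal S$ disjoint from $L$ consists of spheres bounding balls in $M$, each containing at least two marks. Regard the outermost of these balls as new marks. This identifies $L\cap\operatorname{lk}\sigma$ with the complex $L$ for $M$ with fewer marks, which is contractible by induction. Hence $L\simeq\mathcal S$.

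**Step 2: comparison with sphere systems.** Taking isotopy classes defines a functor from the category in (P3) to the poset of simplices of $L$. By Quillen's Theorem A, it suffices to show that, for each simplex $\sigma$, the nonempty systems with all classes in $\sigma$ form a contractible category.

Let $K(F)$ be the space of $F$-indexed systems of this kind. It is a union of components of the homotopy fibre of a map of 1-types, so it is a 1-type. Its components are the isotopy classes of parametrised systems. Its fundamental groups are the kernels computed in Lemma 7.2.

Choose disjoint collars $S^2\times\mathbb R$ representing the vertices of $\sigma$. Taking slices of these collars gives a natural map
$$\mathrm{Inj}(F,\sigma\times\mathbb R)\times O(3)^F\longrightarrow K(F).$$

This map is onto on $\pi_0$, because a sphere system is determined up to isotopy by the classes of its spheres, counted with multiplicity [La].

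It is also injective on $\pi_0$. An isotopy cannot reverse a nonseparating sphere, whose homology class has infinite order. It cannot reverse a separating sphere, since it preserves the side containing a given mark. It therefore also preserves the order in each stack of parallel spheres. No such stack closes up cyclically, since $M^\circ\ne S^1\times S^2$.

On $\pi_1$, rotating a sphere $s$ once gives $\tau_s^+\tau_s^-$. So the map is an isomorphism on $\pi_1$ by Lemma 7.2. Therefore, naturally in $F$,
$$K(F)\simeq\pi_0\mathrm{Inj}(F,\sigma\times\mathbb R)\times(\tau_{\le1}O(3))^F .$$
Adjoin a new last element in one fixed copy of $\mathbb R$, labelled by $1\in O(3)$. As in the proof of (P2), this endofunctor contracts the category.

**Step 3: the unmarked case.** Let $M$ have no marks. Let $\mathcal E(T,F)$ be the moduli space of $M$ with marks $T$ and an $F$-indexed system of essential spheres. Property (P2) and the marked case give
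$$\operatorname*{hocolim}_{F\ne\emptyset}\mathcal E(\emptyset,F)\simeq\operatorname*{hocolim}_{T,F\ne\emptyset}\mathcal E(T,F)\simeq\operatorname*{hocolim}_{T\ne\emptyset}\mathcal E(T,\emptyset)\simeq\mathcal M(M).$$
All these equivalences lie over $\mathcal M(M)$. Taking homotopy fibres gives (P3).

This completes the proofs of all the theorems. ∎

**Remark.** One cannot replace $\widehat{B\Gamma}$ by $B\Gamma$ for closed manifolds in general. Let $M=\#_gS^1\times S^2$ with $g\ge8$. The twist about a fixed ball is trivial [HW, §2], and $\pi_1M$ has trivial centre. Hence $\pi_2\widehat{B\Gamma}(M)=\mathbb Z/2$, and the map $\widehat{B\Gamma}(M)\to B\Gamma(M)$ has relative $H_3$ equal to $\mathbb Z/2$.

By Lemma 2.1, the map $\Gamma(M\ \mathrm{rel}\ D^3)\to\Gamma(M)$ is therefore not an isomorphism on both $H_2$ and $H_3$. So [HW, Theorem 6.3], on filling in the last boundary sphere, needs this correction for mapping class groups. In Case 2 of its proof, the group $(\mathbb Z/2)^{p+1}$ need not inject when no boundary sphere remains. We have not used that theorem.
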